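\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Map}{\mathbf{Map}}
\newcommand{\resp}{\mathbf{respond}}
\newcommand{\decide}{\mathbf{decide}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\prk}{prk}
\DeclareMathOperator{\im}{im}

\begin{document}

\title{Elementary algebra and geometry in polynomial functors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Blatter, Draisma, and Ventura gave algorithms that pass between equations
and parameterisations for Zariski-closed subsets of polynomial functors.
We extend this to the entire first-order theory of tensors. Over any field
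of characteristic zero, and more generally over any valued field of residue
characteristic zero, a tuple of tensors in high dimension satisfies a given
formula if and only if its general restriction to a space of explicitly
bounded dimension does. Hence over $\RR$, $\CC$, and $\QQ_p$ an algorithm
determines, for any statement built from tensor equations, connectives,
quantifiers, and closures, all dimensions in which it holds. We also obtain
real and $p$-adic implicitisation and parameterisation. On the negative
side, allowing contraction with vectors makes the theory undecidable, and
the functorial Tarski--Seidenberg theorem conjectured by Blatter is false.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Elimination}
Finding equations for the image closure of a polynomial map is one instance
of the elimination of quantifiers. Tarski \cite{Tar51} showed that over
$\RR$ and $\CC$ all quantifiers can be eliminated, so that every statement
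of elementary algebra and geometry in a \emph{fixed} dimension can be decided
by an algorithm. The same is true over $\QQ_p$ \cite{AK65,Mac76,PR84}.

\subsection{Elimination in all dimensions at once}
Questions about tensors usually concern \emph{all} dimensions. Here the role
of affine spaces is played by polynomial functors, such as
$V\mapsto V^{\otimes 3}$ or $V\mapsto S^4V\oplus S^2V$.

\begin{ex}\label{ex:Intro}
A homogeneous polynomial has \emph{strength} $\leq k$ if it is a sum of $k$
products of two forms of lower degree. Fix $k$ and the degree.
\begin{enumerate}
\item For which numbers of variables is the set of forms of strength
$\leq k$ closed? It is not always closed \cite{BBOV22}.
\item Which real forms are limits of real forms of strength $\leq k$? Do
finitely many inequalities describe them in any number of variables?
\item Which cubics have a decomposition $\ell_1q_1+\cdots+\ell_kq_k$ such
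that every other such decomposition has its linear forms in the span of the
$\ell_i$?
\end{enumerate}
\end{ex}

Draisma \cite{Dra19} proved that a Zariski-closed subset of a polynomial
functor is determined in one fixed dimension. Bik, Draisma, Eggermont, and
Snowden \cite{BDES23a} parameterised such subsets and proved a Chevalley
theorem in infinite dimension. Over an algebraically closed field, the latter
amounts to a non-effective elimination of quantifiers in the limit. Blatter,
Draisma, and Ventura \cite{BDV22} made implicitisation and parameterisation
of closed subsets algorithmic; their implicitisation algorithm is a search
without an a priori bound. Blatter \cite{Bla24} proved a Chevalley theorem
over $\CC$ for subsets stable under linear maps. Over $\RR$ he treated images
of Zariski-closed subsets and conjectured a full Tarski--Seidenberg theorem.
Explicit bounds have been found in special cases, such as cubics of strength
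two \cite{FGOV25}.

The general results above rest on Noetherianity of the Zariski topology,
which gives no control over real or $p$-adic limits.

\subsection{Main result}
We consider formulas whose variables range over scalars and over multilinear
forms on $K^n$, with $n$ unspecified. Tensors may be added, scaled, multiplied,
and have their arguments permuted. If $K$ has a valuation, a formula may also
compare the size of a tensor to that of a scalar.

\begin{thm}[Main Theorem; see Theorem~\ref{thm:Main} for the bound]
Let $K$ be a field of characteristic zero, or a valued field of residue
characteristic zero. For every first-order formula $\phi$ about tensors there
is an explicit $m_0$, independent of $K$, such that for all $n,m\geq m_0$, a
tuple of tensors on $K^n$ satisfies $\phi$ if and only if its pull-back along
a general linear map $K^m\to K^n$ does.
\end{thm}

If the orders of the tensors and the nesting depth of the quantifier blocks
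are fixed, then $m_0$ is polynomial in the number of tensor variables. Over
$\RR$, $\CC$, and $\QQ_p$, the valued case allows us to add topological closure
to the language. For these fields we obtain the following.
\begin{enumerate}
\item Every sentence holds in a finite or cofinite set of dimensions, and an
algorithm $\decide$ computes that set (Corollary~\ref{cor:Decide}).
\item Every definable subset of a polynomial functor that is stable under
linear maps has a computable implicit description and a computable
parameterisation (Theorem~\ref{thm:Parm} and Corollary~\ref{cor:Decide}).
This applies to the Euclidean closure of the image of a real morphism. For
Zariski-closed subsets over $\CC$ these are the two problems of \cite{BDV22}.
\item The \L ojasiewicz exponents of a morphism, and the pole orders needed to
reach the boundary of its image, are constant from dimension $m_0$ on
(Corollary~\ref{cor:Exponents}).
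\end{enumerate}
In particular, each question in Example~\ref{ex:Intro} reduces to a finite
computation.

\subsection{Structure of the proof}
We give a winning strategy in the Ehrenfeucht--Fra\"iss\'e game between a
tuple and its restriction, by induction on the highest order $e$ of a tensor
that may be played. The tensors of order $e$ are written as sums of products of
lower-order tensors plus a remainder, and the size of the remainder is recorded
by a seminorm. If the remainder is as small as possible, then it behaves like a
free variable of that size. The game in order $e$ thereby reduces to a game in
order $e-1$ with one additional round.

That forms of high strength behave like free variables is the insight of
\cite{AH20,ESS19}. Differentiating a relation to produce a decomposition goes
back to \cite{Dra19,BDE19}; see also \cite{BDLZ25}, and \cite{CM21,MZ22} for
versions with rational coefficients that are close to Lemma~\ref{lm:Diff}. Over
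a valued field, the usual process of splitting off low-strength parts does not
end in a bounded number of steps (Example~\ref{ex:Tail}). We therefore work with
approximations whose quality decreases from round to round.

In model theory, the closest result that we know is Baudisch's decidability
theorem for free nilpotent Lie algebras over finite fields \cite{Bau82}. The
elimination theorems in \cite{SAH12,HS22} concern a fixed tensor and quantifiers
over vectors.

\subsection{Outlook}
Our bound is far too large for practical use, but some growth is necessary. The
condition that a bilinear form has rank at most $s^{q-1}$ can be written with
$q$ nested blocks of $s$ tensor variables, and it forces $m_0>s^{q-1}$. We do
not treat positive characteristic or generators of vanishing ideals.

\subsection{Organisation of the paper}
Section~\ref{sec:Prelim} introduces the language and the game, and
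Section~\ref{sec:Approx} constructs approximations. Section~\ref{sec:Restr}
proves the Main Theorem by means of a procedure $\resp$, which is given in
Section~\ref{sec:Respond}. Section~\ref{sec:Appl} derives the consequences
listed above, and Section~\ref{sec:Limits} contains the two negative results.

\section{Preliminaries}\label{sec:Prelim}

\subsection{The ground field}
Let $K$ be a field with a multiplicatively written valuation $|\cdot|$ of any
rank, possibly trivial. Let $\cO$ be the valuation ring, and assume that the
residue field $\kappa$ has characteristic zero. For a vector, a matrix, or a
tensor, $\|\cdot\|$ is the largest absolute value of a coordinate, and
\emph{integral} means that all coordinates lie in $\cO$.

A statement holds for \emph{general} $w^0\in\cO^l$ if it holds whenever the
reduction of $w^0$ avoids the zero set of a certain nonzero polynomial over
$\kappa$. For the trivial valuation this is the usual notion.

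For a tuple $w$ of indeterminates, we give $K(w)$ the Gauss valuation, in which
a polynomial has the largest absolute value of its coefficients. Partial
derivatives do not increase this valuation. Call $f\in K(w)$ \emph{regular} at
$w^0\in\cO^l$ if $f=f_1/f_2$ with $f_1\in K[w]$, $f_2\in\cO[w]$, and
$|f_2(w^0)|=1$. Such functions form a ring closed under partial derivatives,
and they satisfy $|f(w^0)|\leq|f|$. Any given $f$ is regular at a general
$w^0$, with $|f(w^0)|=|f|$.

\subsection{Split seminorms}
A seminorm $N$ on a finite-dimensional space $L$ is \emph{split} if
$N(\lambda)=\|f(\lambda)\|$ for a linear map $f:L\to K^p$.

Every subspace $W\subseteq K^p$ has an \emph{echelon basis}: an integral basis
whose matrix contains an identity submatrix of size $\dim W$. To find it, take
any basis, invert a maximal square submatrix whose determinant has the largest
absolute value, and use Cramer's rule. The norm of a vector of $W$ is the norm
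of its coordinate vector in this basis. Reading off the pivot coordinates gives
a projection $K^p\to W$ that does not increase norms.

\begin{lm}\label{lm:Linear}
Let $N=\|f(\cdot)\|$ be a split seminorm on $L$.
\begin{enumerate}
\item There is an \emph{adapted} basis $(\lambda_b)$ of $L$, meaning that
$N(\lambda_b)\in\{0,1\}$ and $N(\sum c_b\lambda_b)=\max_b|c_b|N(\lambda_b)$.
\item If $g:L\to K^{p'}$ is linear and $\|g(\cdot)\|\leq N$, then $g=Gf$ for an
integral matrix $G$.
\item Every subspace $L_1$ has a complement $L_2$ such that
$N(\lambda_1+\lambda_2)=\max(N(\lambda_1),N(\lambda_2))$ for $\lambda_i\in L_i$.
If a finite group acts on $L$ and preserves $N$ and $L_1$, then $L_2$ can be
chosen stable.
\item If $g$ is a linear surjection defined on $L$, then
$\min\{N(\lambda)\mid g(\lambda)=\mu\}$ exists and is a split seminorm in $\mu$.
\item If the symmetric group $S_e$ acts on $L$ and preserves $N$, and
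$h\geq\dim L$, then $N=\|\iota(\cdot)\|$ for an equivariant linear map
$\iota:L\to K[S_e]^h$.
\end{enumerate}
\end{lm}

\begin{proof}
For (1), lift an echelon basis of $f(L)$ and add a basis of $\ker f$. For (2),
note that $g$ factors through $f(L)$, and compose with the projection onto
$f(L)$. For (3), let $p_0$ be the projection onto $f(L_1)$, and choose a
projection $p_1:L\to L_1$ with $fp_1=p_0f$. It does not increase $N$, and neither
does its average over the group. Take for $L_2$ the kernel of that average.
For (4), apply (3) to $\ker g$. For (5), use (1) to write $N=\max_{j\leq h}|\ell_j|$
with linear forms $\ell_j$, and put
$\iota(\lambda)=(\sum_\sigma\ell_j(\sigma^{-1}\lambda)\sigma)_j$.
\end{proof}

\subsection{Tensors and terms}
Throughout, we fix $d\geq1$ and put
\[ C:=6d^2. \]
For $1\leq e\leq d$, let $T_e(n)$ be the space of $e$-linear forms on $K^n$,
which we call \emph{tensors of order $e$}. The group $S_e$ permutes their
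arguments. A matrix $\pi\in K^{n\times m}$ gives a pull-back, or
\emph{restriction}, $\pi^*:T_e(n)\to T_e(m)$. We do not require $m\leq n$. If
$\pi$ is integral, then $\pi^*$ does not increase norms.

Given variables $X_1,\ldots,X_k$ with prescribed orders, a \emph{term} of order
$D\leq d$ is a formal linear combination of expressions
$\sigma(X_{i_1}\otimes\cdots\otimes X_{i_p})$ of total order $D$, where
$\sigma\in S_D$. A term can be evaluated in any dimension, and evaluation commutes
with restriction.

This covers all polynomial functors of degree at most $d$. Each is a direct sum
of a constant space and of Schur functors, and a Schur functor is cut out in
some $T_e$ by the equation $\epsilon X=X$ for an idempotent $\epsilon\in\QQ[S_e]$.
By Schur--Weyl duality, the finite-dimensional space $\Map(G,P)$ of morphisms
between two sums of spaces $T_e$ consists of tuples of terms. Likewise, a
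morphism defined on $A\times G$, for an affine variety $A$, is given by terms
whose coefficients are regular functions on $A$.

\subsection{Formulas}
\begin{de}
Formulas have scalar variables and tensor variables. The atomic formulas are
\begin{itemize}
\item $(c_1,\ldots,c_l)\in R$, where $R$ is any subset of $K^l$; and
\item $\|\Phi\|\leq|c|$, where $\Phi$ is a term, and $c$ and the coefficients
of $\Phi$ are scalar variables or constants.
\end{itemize}
Formulas are built from these with connectives, scalar quantifiers, and
\emph{blocks} $\exists X_1\cdots\exists X_j$ or $\forall X_1\cdots\forall X_j$ of
tensor quantifiers. A formula has \emph{complexity} $(q,s)$ if it has at most
$s$ free tensor variables, each block has at most $s$ variables, and blocks are
nested at most $q$ deep.
\end{de}

Taking $c=0$ gives the equation $\Phi=0$. A formula is interpreted in dimension
$n$ by letting all its tensor variables range over tensors on $K^n$. Scalar
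quantifiers do not contribute to the complexity.

\subsection{The game}
Let $x$ and $\tilde x$ be tuples of tensors on $K^n$ and $K^{\tilde n}$, with
matching orders that are at most $e$.

\begin{de}
We write $x\equiv^e_{0,s}\tilde x$, or just $x\equiv_0\tilde x$, if
$\|\Phi(x)\|=\|\Phi(\tilde x)\|$ for all terms $\Phi$ over $K$ of order at most
$d$. We write $x\equiv^e_{q+1,s}\tilde x$ if for each tuple $y$ of at most $s$
tensors of order at most $e$ on $K^n$ there is a tuple $\tilde y$ on
$K^{\tilde n}$ with $(x,y)\equiv^e_{q,s}(\tilde x,\tilde y)$, and the same holds
with the two sides exchanged.
\end{de}

These relations persist when $q$ is lowered and when corresponding entries are
deleted. For $e=0$ all tuples are empty and the relations always hold. By
induction on formulas, if $x\equiv^d_{q,s}\tilde x$, then $x$ and $\tilde x$
satisfy the same formulas of complexity $(q,s)$, for all values of the free
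scalar variables.

\subsection{Partition rank}
The \emph{partition rank} $\prk t$ of $t\in T_e(n)$ is the least number of
products $\sigma(a\otimes b)$, with $a,b$ of positive order, that sum to $t$. For
$e=1$ only $t=0$ has finite partition rank.

Suppose that vectors $v_{j,a}$ are given for $2\leq j\leq e$ and $1\leq a\leq u$.
We then write $I=\{1,\ldots,u\}^{e-1}$, and for $i=(i_2,\ldots,i_e)\in I$ we put
$v_i=(v_{2,i_2},\ldots,v_{e,i_e})$. So $t(\cdot,v_i)$ is a linear form.

\begin{lm}\label{lm:Dependent}
If $\prk t<u$, then $\sum_{i\in I}\gamma_i\,t(\cdot,v_i)=0$ for some
$\gamma_i\in\cO$, one of which is $1$.
\end{lm}

\begin{proof}
For $e=1$ we have $t=0$. For $e\geq2$, in each product the factor that contains
the first argument omits another argument. So each product contributes forms
from a space of dimension at most $u^{e-2}$, and the $u^{e-1}$ forms
$t(\cdot,v_i)$ are dependent. Divide a relation by its largest coefficient.
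\end{proof}

\section{Approximation}\label{sec:Approx}

\subsection{The results}
Fix $1\leq e\leq d$, and let $x$ be a tuple of tensors of order at most $e$ on
$K^n$. Let $L$ be the free $K[S_e]$-module with one generator for each entry of
order $e$. These entries define an equivariant map $L\to T_e(n)$, which we write
as $\lambda\mapsto x(\lambda)$. We call the other entries \emph{lower}.

\begin{de}
An \emph{$r$-approximation} of $x$ is a triple $(a,\Delta,N)$, where
\begin{itemize}
\item $a$ is a tuple of tensors of order $<e$ that contains the lower entries
of $x$;
\item $\Delta$ is an equivariant linear map from $L$ to terms of order $e$ in
variables for the entries of $a$; and
\item $N$ is an $S_e$-invariant split seminorm on $L$;
\end{itemize}
such that, with $\delta(\lambda):=\Delta(\lambda)(a)$, for all $\lambda\in L$:
\begin{align}
\|x(\lambda)-\delta(\lambda)\|&\leq N(\lambda), \tag{A1}\\
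N(\lambda)&\leq\|x(\lambda)-t\| \quad\text{whenever }\prk t\leq r. \tag{A2}
\end{align}
The positions in $a$ of the lower entries of $x$ count as part of $\Delta$.
\end{de}

In the following two propositions, $x$ has at most $k\geq1$ entries, $h:=d!\,k$,
and $r\geq4^dh$. In particular, $\dim L\leq h$.

\begin{prop}\label{prop:Exists}
There is an $r$-approximation $(a,\Delta,N)$ of $x$ such that
\begin{enumerate}
\item $a$ has at most $r^C$ entries;
\item each $\Delta(\lambda)$ is a linear combination of at most $r^C-r$ expressions
$\sigma(X\otimes X')$; and
\item for $m\geq r^C$ and general $\pi\in\cO^{n\times m}$, the triple
$(\pi^*a,\Delta,N)$ is an $r$-approximation of $\pi^*x$.
\end{enumerate}
\end{prop}

\begin{prop}\label{prop:Norms}
If $(a,\Delta,N)$ and $(\tilde a,\Delta,N)$ are $r$-approximations of $x$ and
$\tilde x$, and $a\equiv_0\tilde a$, then $x\equiv_0\tilde x$.
\end{prop}

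\subsection{Differentiating a linear relation}

\begin{lm}\label{lm:Diff}
Let $w$ be a tuple of indeterminates that includes the coordinates of vectors
$v_2,\ldots,v_e$. Consider a linear form
\[ \omega=\sum_b c_b\,x_b(\cdot,v_2,\ldots,v_e)+\sum_j c'_j\ell_j\in K(w)^n \]
with at most $p$ summands in total. Assume that $x_b\in T_e(n)$, that each
$\ell_j\in K[w]^n$ is independent of at least one of $v_2,\ldots,v_e$, and that
all $c_b,c'_j\in K(w)$ are regular at $w^0$. Then there is a $t\in T_e(n)$ with
\[ \prk t\leq2^{e-1}p \quad\text{and}\quad
\Big\|\sum_b c_b(w^0)x_b-t\Big\|\leq\|\omega\|. \]
\end{lm}

\begin{proof}
Evaluate $\omega$ at a vector $z_1$, and for each $j=2,\ldots,e$ differentiate
with respect to $v_j$ in a direction $z_j$. The result is an $e$-linear form in
$z_1,\ldots,z_e$. Its coefficients are iterated partial derivatives of those of
$\omega$, so its value at $w^0$ has norm at most $\|\omega\|$.

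By the Leibniz rule, a summand $c\ell$ of $\omega$ contributes
\[ \sum_{J\subseteq\{2,\ldots,e\}}
(\partial_Jc)(z_J)\cdot(\partial_{J^c}\ell)(z_1,z_{J^c}), \]
where $J^c$ is the complement of $J$ in $\{2,\ldots,e\}$. At $w^0$, each term with
$J\neq\emptyset$ is a product of two tensors of positive order. The term with
$J=\emptyset$ is $c_b(w^0)x_b$ for a summand of the first kind and zero for one
of the second kind. Let $-t$ be the sum of all terms with $J\neq\emptyset$.
\end{proof}

\subsection{Detecting low rank on a restriction}

\begin{lm}\label{lm:Detect}
Let $x:L\to T_e(n)$ be linear, with $\dim L\leq h$. Let $r\geq4^dh$ and
$m\geq r^{2d}$. For general $\pi\in\cO^{n\times m}$ there is a split seminorm
$N_\pi$ on $L$ such that for all $\lambda\in L$:
\begin{enumerate}
\item[(a)] $\|x(\lambda)-t\|\leq N_\pi(\lambda)$ for some $t\in T_e(n)$ with
$\prk t\leq r^{2d}$;
\item[(b)] $N_\pi(\lambda)\leq\|\pi^*x(\lambda)-t\|$ for all $t\in T_e(m)$ with
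$\prk t\leq r$.
\end{enumerate}
\end{lm}

\begin{proof}
Put $u=r+1$ and $p=hu^{e-1}$. From $u\leq2r$ and $r\geq4^dh$ we get
\[ p+(e-1)u\leq r^{2d} \quad\text{and}\quad u^{e-1}2^{e-1}p\leq r^{2d}. \]
Let $w$ be an $n\times m$-matrix of indeterminates. Name $(e-1)u$ of its columns
$v_{j,a}$, and $p$ further columns $z_1,\ldots,z_p$. For
$c=(c_i)_{i\in I}\in(L\otimes K(w))^I$ define
\[ \omega(c)=\sum_{i\in I}x(c_i)(\cdot,v_i), \qquad
M(c)=\big(\omega(c)(z_1),\ldots,\omega(c)(z_p)\big). \]
We claim that $\|M(c)\|=\|\omega(c)\|$. The image of $\omega$ has dimension
$p'\leq p$, and it has an echelon basis whose entries do not involve the $z_l$.
Evaluate this basis at $z_1,\ldots,z_{p'}$. The determinant of the resulting
integral matrix is a polynomial in the $z_l$ with integral coefficients, and it
takes the value $1$ at suitable unit vectors. So it has absolute value $1$, and
the claim follows.

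Choose a basis $(c^\beta)$ of $(L\otimes K(w))^I$ that consists of a basis of
$\ker M$ and lifts of an echelon basis of $\im M$. For general $\pi$, all $c^\beta$
are regular at $\pi$ and the $c^\beta(\pi)$ form a basis of $L^I$. Let
$M_\pi:L^I\to K^p$ be the value of $M$ at $\pi$. The echelon basis of $\im M$
specialises to an echelon basis of $\im M_\pi$. Hence every
$c=\sum_\beta\theta_\beta c^\beta(\pi)\in L^I$ has the lift
$\hat c=\sum_\beta\theta_\beta c^\beta$, regular at $\pi$, with
\[ \|\omega(\hat c)\|=\|M(\hat c)\|=\|M_\pi(c)\|. \]
Fix $i\in I$ and expand $\omega(\hat c)$ in a basis of $L$. For $i'\neq i$, the
tuple $v_{i'}$ omits one of the vectors in $v_i$. So Lemma~\ref{lm:Diff}, applied
with the vectors $v_i$, gives
\begin{equation}\label{eq:Close}
\|x(c_i)-t\|\leq\|M_\pi(c)\| \quad\text{for some $t$ with }\prk t\leq2^{e-1}p.
\end{equation}
Now define
\[ N_\pi(\lambda)=\min\Big\{\max_{i\in I}\|M_\pi(c^{(i)})\| \ \Big|\
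c^{(i)}\in L^I,\ \sum_{i\in I}c^{(i)}_i=\lambda\Big\}. \]
This is a split seminorm by Lemma~\ref{lm:Linear}(4). Summing \eqref{eq:Close}
over $i$, with $c=c^{(i)}$, gives (a).

For (b), let $v^0_{j,a}$ and $z^0_l$ be the unit vectors of $K^m$ that correspond to
the named columns. Lemma~\ref{lm:Dependent} gives
$\sum_i\gamma_it(\cdot,v^0_i)=0$ with $\gamma_i\in\cO$ and $\gamma_{i_0}=1$. Take
$c^{(i_0)}=(\gamma_i\lambda)_i$ and all other $c^{(i)}$ zero. The $l$-th entry of
$M_\pi(c^{(i_0)})$ is $\sum_i\gamma_i(\pi^*x(\lambda)-t)(z^0_l,v^0_i)$, whose
absolute value is at most $\|\pi^*x(\lambda)-t\|$.
\end{proof}

\subsection{Existence of approximations}

\begin{proof}[Proof of Proposition~\ref{prop:Exists}]
Apply Lemma~\ref{lm:Detect} with $r^{2d}$ in place of $r$, and fix one matrix
$\pi_0$ for which its conclusion holds. Put
$N(\lambda)=\max_{\sigma\in S_e}N_{\pi_0}(\sigma\lambda)$. Neither $\pi_0^*$ nor
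$\sigma$ increases norms or partition ranks, so (b) gives
\begin{equation}\label{eq:Strong}
N(\lambda)\leq\|x(\lambda)-t\| \quad\text{whenever }\prk t\leq r^{2d}.
\end{equation}
In particular (A2) holds.

Let $(\lambda_b)$ be a basis adapted to $N$. By (a) there are $t_b$ with
$\prk t_b\leq R:=r^{4d^2}$ and $\|x(\lambda_b)-t_b\|\leq N(\lambda_b)$. Let $a$
consist of the lower entries of $x$ and the factors in decompositions of the $t_b$.
Let $\Delta_0$ be the linear map that sends $\lambda_b$ to the term expressing
$t_b$. It satisfies (A1), because the basis is adapted. So does the equivariant map
\[ \Delta(\lambda)=\frac1{e!}\sum_{\sigma\in S_e}\sigma^{-1}\Delta_0(\sigma\lambda), \]
because $N$ is invariant and $|e!|=1$. Items (1) and (2) follow from
$k+2hR\leq r^C$ and $e!\,hR\leq r^2R/16\leq r^C-r$.

For (3), condition (A1) is clearly inherited by $\pi^*x$. Apply
Lemma~\ref{lm:Detect} again, now with $r$ itself. By (a) and \eqref{eq:Strong} we
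have $N\leq N_\pi$, and then (b) gives (A2) for $\pi^*x$.
\end{proof}

\subsection{Norms of terms}

\begin{proof}[Proof of Proposition~\ref{prop:Norms}]
Let $\Phi$ be a term of order $D\leq d$, and let $v=(v_1,\ldots,v_D)$ be vectors
of indeterminates. For $J\subseteq\{1,\ldots,D\}$, write $v_J$ for the vectors
$v_j$ with $j\in J$, in increasing order. Fix a basis $(\lambda_b)$ adapted to $N$.
Let $f=(f_\alpha)$ be the family consisting of the polynomials
\[ f_{J,b}=x(\lambda_b)(v_J) \qquad (|J|=e) \]
and the polynomials $(\sigma y)(v_J)$, where $y$ is a lower entry of $x$, $\sigma$
permutes its arguments, and $|J|$ is its order. This family has at most $2^dh$
members. We have $\Phi(x)(v)=\Psi(f)$ for a polynomial $\Psi$ over $K$ that depends
only on $\Phi$ and the basis. In each monomial of $\Psi$ the sets $J$ partition
$\{1,\ldots,D\}$. Note that $\|\Phi(x)\|=|\Psi(f)|$.

Call $(J,b)$ \emph{free} if $N(\lambda_b)=1$. We claim that for free $(J,b)$ and
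arbitrary $c_\alpha\in K(v)$,
\begin{equation}\label{eq:Jacobian}
|c_{J,b}|\leq\Big\|\sum_\alpha c_\alpha\nabla f_\alpha\Big\|,
\end{equation}
where $\nabla$ is the gradient in all coordinates of $v$. Let $j=\min J$, and let
$\omega$ be the part of $\sum c_\alpha\nabla f_\alpha$ that belongs to $v_j$. It
consists of $\sum_{b'}c_{J,b'}\,x(\lambda_{b'})(\cdot,v_{J\setminus j})$ and of
summands coming from sets $J'\neq J$ with $j\in J'$ and $|J'|\leq e$. Each such
$J'$ omits an element of $J\setminus j$. Choose a point $v^0$ at which all
$c_\alpha$ are regular and $|c_{J,b}(v^0)|=|c_{J,b}|$. As $2^{e-1}2^dh\leq r$,
Lemma~\ref{lm:Diff} and (A2) give
\[ |c_{J,b}|\leq N\Big(\sum_{b'}c_{J,b'}(v^0)\lambda_{b'}\Big)\leq\|\omega\|. \]
This proves \eqref{eq:Jacobian}.

By Lemma~\ref{lm:Linear}(2), applied over $K(v)$, there is therefore a combination
$\xi$ of the partial derivatives, with coefficients in $K(v)$ of absolute value at
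most $1$, that sends $f_{J,b}$ to $1$ and all other $f_\alpha$ to $0$. For every
polynomial $\Psi'$ over $K$ it follows that
\[ |(\partial_{J,b}\Psi')(f)|=|\xi(\Psi'(f))|\leq|\Psi'(f)|. \]
Introduce a new indeterminate $Z_{J,b}$ for each free pair, and put $Z_\alpha=0$
for the other indices. As $\Psi$ has degree at most one in each variable, the
coefficients of $\Psi(f+Z)$ with respect to $Z$ are $\Psi(f)$ and values of
iterated derivatives of $\Psi$ in free directions. Hence
\[ |\Psi(f+Z)|=|\Psi(f)|=\|\Phi(x)\|. \]
By (A1), the substitution
$Z_{J,b}\mapsto Z_{J,b}-(x(\lambda_b)-\delta(\lambda_b))(v_J)$ is an automorphism of
$\cO[v,Z]$, so it preserves the Gauss valuation. Also by (A1), we have
$x(\lambda_b)=\delta(\lambda_b)$ when $N(\lambda_b)=0$. We conclude that
\[ \|\Phi(x)\|=|\Psi(f^\delta+Z)|, \]
where $f^\delta$ is $f$ with each $x(\lambda_b)$ replaced by $\delta(\lambda_b)$.

In $\Psi(f^\delta+Z)$, the coefficient of a monomial in $Z$ is a constant or a term
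in $a$, evaluated at the vectors $v_j$ that the monomial does not use. These
constants and terms depend only on $\Phi$, $\Delta$, and the basis, and
$\|\Phi(x)\|$ is the largest of their norms. The same expression in $\tilde a$
computes $\|\Phi(\tilde x)\|$.
\end{proof}

\section{General restrictions}\label{sec:Restr}

\subsection{The result}
The Main Theorem takes the following precise form. The lower bound on $s$ is
harmless, since $s$ may always be increased.

\begin{thm}\label{thm:Main}
Let $q\geq0$ and $s\geq4^dd!\,(q+1)$, and put
\[ m_0:=s^{\,C^{d(q+d+1)}}, \qquad C=6d^2. \]
Let $n,m\geq m_0$, and let $x$ be a tuple of at most $s$ tensors of order at most
$d$ on $K^n$. Then $x\equiv^d_{q,s}\pi^*x$ for general $\pi\in\cO^{n\times m}$. In
particular, $x$ and $\pi^*x$ satisfy the same formulas of complexity $(q,s)$, for
all values of the free scalar variables.
\end{thm}

\subsection{Linked tuples}\label{ssec:Linked}
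Fix $1\leq e\leq d$, and $q,s$ as in the theorem. Put
\[ k=(q+1)s,\qquad h=d!\,k,\qquad r_j=s^{2C^j},\qquad S=r_{q+1}. \]
Then $r_0\geq4^dh$ and $r_{j+1}=r_j^C$.

\begin{de}
Let $0\leq j\leq q$. Two tuples $x,\tilde x$ of tensors of order at most $e$ are
\emph{$j$-linked} if they have $r_j$-approximations $(a,\Delta,N)$ and
$(\tilde a,\Delta,N)$ with $a\equiv^{e-1}_{j+1,S}\tilde a$.
\end{de}

\begin{prop}\label{prop:Respond}
Let $0\leq j<q$, and let $x,\tilde x$ be $(j+1)$-linked tuples in dimensions
$n,\tilde n\geq S$. Let $y$ be a tuple of tensors of order at most $e$ on $K^n$ such
that $(x,y)$ has at most $k$ entries. Then there is a $\tilde y$ such that $(x,y)$
and $(\tilde x,\tilde y)$ are $j$-linked.
\end{prop}

We prove this in Section~\ref{sec:Respond}.

\begin{cor}\label{cor:Linked}
If $x,\tilde x$ are $q$-linked tuples with at most $s$ entries, in dimensions at
least $S$, then $x\equiv^e_{q,s}\tilde x$.
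\end{cor}

\begin{proof}
We show by induction on $j$ that $j$-linked tuples with at most $(q+1-j)s$ entries
are related by $\equiv^e_{j,s}$. The case $j=0$ is Proposition~\ref{prop:Norms}. The
induction step is Proposition~\ref{prop:Respond}, since being linked is symmetric.
\end{proof}

\subsection{Induction on the order}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Put $\mu_e(q,s)=s^{C^{e(q+e+1)}}$. We prove by induction on $e$, for all admissible
$(q,s)$, that if $x$ has at most $s$ entries, all of order at most $e$, and
$n,m\geq\mu_e(q,s)$, then $x\equiv^e_{q,s}\pi^*x$ for general $\pi$. For $e=0$ there
is nothing to prove.

Let $e\geq1$. The pair $(q+1,S)$ is admissible, because $S\geq2s$. Since
$S\leq s^{C^{q+e+1}}$, we have
\begin{equation}\label{eq:Sizes}
S\leq\mu_{e-1}(q+1,S)=S^{\,C^{(e-1)(q+e+1)}}\leq\mu_e(q,s).
\end{equation}
Take the $r_q$-approximation $(a,\Delta,N)$ of $x$ from
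Proposition~\ref{prop:Exists}. The tuple $a$ has at most $S$ entries. For general
$\pi$, the triple $(\pi^*a,\Delta,N)$ is an $r_q$-approximation of $\pi^*x$, and
$a\equiv^{e-1}_{q+1,S}\pi^*a$ by induction. So $x$ and $\pi^*x$ are $q$-linked, and
Corollary~\ref{cor:Linked} applies.
\end{proof}

\section{Answering a move}\label{sec:Respond}

\subsection{An instructive example}

\begin{ex}\label{ex:Tail}
Let $K=\CC((\tau))$, let $y_1,\ldots,y_n$ be the coordinates on $K^n$, and put
$x=\sum_{i=1}^n\tau^iy_i\otimes y_i$. For $r<n$, the first $r$ summands are a best
approximation of $x$ by a form of rank $r$, with error $|\tau|^{r+1}$. The rescaled
remainder again has rank one modulo $\tau$. So no decomposition of bounded length
leaves a remainder whose reduction has high rank.

Nevertheless, by Proposition~\ref{prop:Norms}, for large $r$ the norms of terms do
not change if the remainder is replaced by $\tau^{r+1}\sum_{i>r}y_i\otimes y_i$. A
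move that splits off many fewer than $r$ summands can be copied on the other side.
The price is that the next approximation has a smaller value of $r$.
\end{ex}

\subsection{Fresh tensors}
The part of a move that is unrelated to the current position will be answered with
tensors of the following kind. We identify $p$-tuples in $T_e(n)$ with equivariant
maps $g:K[S_e]^p\to T_e(n)$, and we call $g$ \emph{$r$-fresh} if
\[ \|g(\nu)\|\leq\|\nu\|\leq\|g(\nu)-t\| \quad\text{for all $\nu$ and all $t$ with }
\prk t\leq r. \]

\begin{lm}\label{lm:Fresh}
There is a $p$-tuple $\zeta$ of tensors of order $e$, involving at most $pd(r+1)^d$
coordinates, such that $\zeta+g'$ is $r$-fresh for every integral tuple $g'$ that
involves only other coordinates.
\end{lm}

\begin{proof}
Put $u=r+1$. With distinct coordinate functions $y$, define
\[ \zeta_\beta=\sum_{i\in I}y_{\beta,1,i}\otimes y_{\beta,2,i_2}\otimes\cdots\otimes
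y_{\beta,e,i_e} \qquad (\beta=1,\ldots,p). \]
The tuple $g=\zeta+g'$ is integral, which gives the first inequality. For the
second, after applying a permutation to $\nu$ and $t$, we may assume that a largest
coefficient $c$ of $\nu$ is that of the identity in some component $\beta$. Apply
Lemma~\ref{lm:Dependent} to $t$ and the unit vectors $v_{j,a}$ dual to the
$y_{\beta,j,a}$; say $\gamma_{i_0}=1$. Let $z$ be the unit vector dual to
$y_{\beta,1,i_0}$. Then $g(\nu)(z,v_i)$ is $c$ for $i=i_0$ and zero otherwise.
Therefore $\sum_i\gamma_i(g(\nu)-t)(z,v_i)=c$, and $\|g(\nu)-t\|\geq|c|=\|\nu\|$.
\end{proof}

\begin{lm}\label{lm:Relative}
Let $r\geq4^dh$ and $\tilde n\geq r^C$. Let $\tilde x:L\to T_e(\tilde n)$ be linear,
and let $L''$ be an $S_e$-module with an invariant split seminorm $N'$, where
$\dim L,\dim L''\leq h$. Then there is an equivariant $\rho:L''\to T_e(\tilde n)$ with
\[ \|\rho(\nu)\|\leq N'(\nu)\leq\|\rho(\nu)+\tilde x(\lambda)-t\| \]
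for all $\nu\in L''$, $\lambda\in L$, and $t$ with $\prk t\leq r$.
\end{lm}

\begin{proof}
Take $\iota:L''\to K[S_e]^h$ as in Lemma~\ref{lm:Linear}(5). Since
\[ h(h+1)\,d\,((h+1)r+1)^d\leq r^{2d+2}\leq r^C, \]
Lemma~\ref{lm:Fresh} gives an $(h+1)r$-fresh map $(K[S_e]^h)^{h+1}\to T_e(\tilde n)$.
Let $g_0,\ldots,g_h$ be its components. If none of the maps $\rho=g_l\iota$ works,
then after scaling we find $\nu_l\in K[S_e]^h$, $\lambda_l\in L$, and $t_l$ with
\[ \|\nu_l\|=1,\qquad \prk t_l\leq r,\qquad
\|g_l(\nu_l)+\tilde x(\lambda_l)-t_l\|<1. \]
There is a relation $\sum_{l=0}^hc_l\lambda_l=0$ with $\max|c_l|=1$. It gives
$\|\sum g_l(c_l\nu_l)-\sum c_lt_l\|<1$, contrary to freshness.
\end{proof}

\subsection{The procedure $\resp$}
Assume the hypotheses of Proposition~\ref{prop:Respond}, and let $(a,\Delta,N)$ and
$(\tilde a,\Delta,N)$ be the $r_{j+1}$-approximations that link $x$ and $\tilde x$.
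The procedure $\resp$ constructs $\tilde y$ as follows; remarks needed for the proof
are in italics.

\begin{enumerate}
\item Put $x'=(x,y)$, and choose an $r_j$-approximation $(b,\Delta',N')$ of $x'$ as in
Proposition~\ref{prop:Exists}.

\emph{The module $L$ of $x$ is a submodule of the module $L'$ of $x'$. The tuple $b$
has at most $r_{j+1}\leq S$ entries.}

\item Use $a\equiv^{e-1}_{j+2,S}\tilde a$ to choose $\tilde b$ with
\begin{equation}\label{eq:Lower}
(a,b)\equiv^{e-1}_{j+1,S}(\tilde a,\tilde b).
\end{equation}

\emph{Write $\delta,\tilde\delta$ for the values of $\Delta$ at $a,\tilde a$, and
$\delta',\tilde\delta'$ for those of $\Delta'$ at $b,\tilde b$. All values of
$\delta'$ and $\tilde\delta'$ have partition rank at most $r_{j+1}-r_j$. Since
\eqref{eq:Lower} preserves equalities between entries, $\tilde b$ contains the lower
entries of $\tilde x$ in the right positions.}

\item Choose a stable complement $L''$ of $L$ in $L'$ as in Lemma~\ref{lm:Linear}(3),
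for the seminorm $N'$.

\item Choose $\rho:L''\to T_e(\tilde n)$ as in Lemma~\ref{lm:Relative}, with
$r=r_{j+1}$.

\emph{This is possible because $\tilde n\geq S\geq r_{j+1}^C$.}

\item For $\lambda\in L$ and $\nu\in L''$, put
\[ \tilde x'(\lambda+\nu)=\tilde x(\lambda)+\tilde\delta'(\nu)+\rho(\nu). \]
Return the tuple $\tilde y$ whose entries of order $e$ are the values of $\tilde x'$
at the generators belonging to $y$, and whose lower entries are read off from
$\tilde b$.

\emph{The map $\tilde x'$ is equivariant and extends $\tilde x$, so it is the map
defined by $(\tilde x,\tilde y)$.}
\end{enumerate}

\subsection{Correctness of $\resp$}

\begin{proof}[Proof of Proposition~\ref{prop:Respond}]
By \eqref{eq:Lower} we have $b\equiv^{e-1}_{j+1,S}\tilde b$. So it suffices to show
that $(\tilde b,\Delta',N')$ is an $r_j$-approximation of $(\tilde x,\tilde y)$. Let
$\lambda\in L$ and $\nu\in L''$.

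We first prove (A1). By (A2) for $x$ and (A1) for $x'$,
\[ N(\lambda)\leq\|x(\lambda)-\delta'(\lambda)\|\leq N'(\lambda). \]
With (A1) for $x$, this gives $\|\delta(\lambda)-\delta'(\lambda)\|\leq N'(\lambda)$.
The left-hand side is the norm of a term in $(a,b)$, so \eqref{eq:Lower} yields
$\|\tilde\delta(\lambda)-\tilde\delta'(\lambda)\|\leq N'(\lambda)$. With (A1) for
$\tilde x$ we get $\|\tilde x(\lambda)-\tilde\delta'(\lambda)\|\leq N'(\lambda)$, and
hence
\[ \|\tilde x'(\lambda+\nu)-\tilde\delta'(\lambda+\nu)\|
\leq\max(N'(\lambda),N'(\nu))=N'(\lambda+\nu). \]

For (A2), let $\prk\tilde t\leq r_j$ and put
$\varepsilon=\|\tilde x'(\lambda+\nu)-\tilde t\|$. The tensor
$\tilde t-\tilde\delta'(\nu)$ has partition rank at most $r_{j+1}$. So the choice of
$\rho$ gives
\[ \|\rho(\nu)\|\leq N'(\nu)\leq\varepsilon, \quad\text{whence}\quad
\|\tilde x(\lambda)+\tilde\delta'(\nu)-\tilde t\|\leq\varepsilon. \]
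Now (A2) and then (A1) for $\tilde x$ give
\[ N(\lambda)\leq\varepsilon \quad\text{and}\quad
\|\tilde\delta(\lambda)+\tilde\delta'(\nu)-\tilde t\|\leq\varepsilon. \]
The last inequality concerns a term in $\tilde a$, $\tilde b$, and the at most
$2r_j\leq S$ factors of $\tilde t$, all of which have order $<e$. At least one round
remains in \eqref{eq:Lower}. Playing these factors in that round, we obtain a
$t\in T_e(n)$ with $\prk t\leq r_j$ and
$\|\delta(\lambda)+\delta'(\nu)-t\|\leq\varepsilon$. By (A1) for $x$ and for $x'$,
\[ \|x'(\lambda+\nu)-\delta(\lambda)-\delta'(\nu)\|
\leq\max(N(\lambda),N'(\nu))\leq\varepsilon. \]
Thus $\|x'(\lambda+\nu)-t\|\leq\varepsilon$, and (A2) for $x'$ gives
$N'(\lambda+\nu)\leq\varepsilon$, as required.
\end{proof}

\section{Implicitisation, parameterisation, and decision}\label{sec:Appl}

\subsection{The result}
Let $q,s,m_0$ be as in Theorem~\ref{thm:Main}, and put
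$G=\bigoplus_{e=1}^dT_e^{m_0}$. A formula of complexity $(q,s)$ defines sets
$X(n)\subseteq K^l\times P(n)$, where $P$ is a sum of at most $s$ functors $T_e$. Call
$X$ \emph{stable} if $(c,x)\in X(n)$ implies $(c,\pi^*x)\in X(m)$ for all $n,m$ and all
$\pi\in K^{n\times m}$. Images of morphisms and their closures are stable.

\begin{thm}\label{thm:Parm}
Let $X$ be stable and defined by a formula of complexity $(q,s)$. Put
\[ A=\{(c,F)\in K^l\times\Map(G,P)\mid(c,F(g))\in X(m_0)\text{ for all }g\in G(m_0)\}. \]
Then for every $n$,
\begin{align}
X(n)&=\{(c,x)\mid(c,\pi^*x)\in X(m_0)\text{ for all }\pi\in K^{n\times m_0}\}
\label{eq:Impl}\\
&=\{(c,F(g))\mid(c,F)\in A,\ g\in G(n)\}.\label{eq:Parm}
\end{align}
\end{thm}

\subsection{Replacing remainders by variables}

\begin{lm}\label{lm:Model}
Let $x\in P(n)$ with $n\geq m_0$. Then $x=F(g)$ for some $g\in G(n)$ and some
$F\in\Map(G,P)$ with the following property. If $\tilde n\geq m_0$ and the entries
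of $\tilde g\in G(\tilde n)$ of each order form an $m_0$-fresh tuple, then
$x\equiv^d_{q,s}F(\tilde g)$.
\end{lm}

\begin{proof}
We keep $m_0$ fixed and use induction on $e$. The statement to be proved concerns
tuples of order at most $e$, the relation $\equiv^e_{q,s}$ for any admissible $(q,s)$
with $\mu_e(q,s)\leq m_0$, and an $F$ that uses only variables of order at most $e$.
The case $e=0$ is trivial.

For $e\geq1$ use the notation of \S\ref{ssec:Linked}, so that $h\leq S\leq m_0$. Take
the $r_q$-approximation $(a,\Delta,N)$ of $x$ from Proposition~\ref{prop:Exists}. By
\eqref{eq:Sizes}, induction applies to $a$ and $(q+1,S)$, and gives $a=F'(g')$. Take
$\iota:L\to K[S_e]^{m_0}$ for $N$ as in Lemma~\ref{lm:Linear}(5). By (A1), the map
$x-\delta$ vanishes on $\ker\iota$. By semisimplicity it equals $g_e\iota$ for some
equivariant $g_e$. So
\[ x(\lambda)=\Delta(\lambda)(F'(g'))+g_e(\iota\lambda). \]
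Together with the expressions in $F'$ for the lower entries, this defines $F$.

Let $\tilde g$ be as in the lemma, with parts $\tilde g'$ and $\tilde g_e$, and put
$\tilde a=F'(\tilde g')$. Then $a\equiv^{e-1}_{q+1,S}\tilde a$. As $\tilde g_e$ is
$S$-fresh and $\prk\Delta(\lambda)(\tilde a)\leq S-r_q$, the triple
$(\tilde a,\Delta,N)$ is an $r_q$-approximation of $F(\tilde g)$. Now apply
Corollary~\ref{cor:Linked}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Parm}]
The inclusion $\subseteq$ in \eqref{eq:Impl} is stability. For $n\geq m_0$ the
converse follows from Theorem~\ref{thm:Main}. For $n<m_0$, choose $\pi$ with a right
inverse $\pi'$ and use $x=\pi'^*\pi^*x$.

By \eqref{eq:Impl}, the set \eqref{eq:Parm} is contained in $X(n)$. Conversely, let
$(c,x)\in X(n)$. Both sets are stable, so we may extend $x$ by zero and assume that
$n\geq m_0$. Write $x=F(g)$ as in Lemma~\ref{lm:Model}. It remains to show that
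$(c,F)\in A$. By Lemma~\ref{lm:Fresh}, an integral $g'\in G(m_0)$ is a restriction of
a tuple $\tilde g$, on more coordinates, that is $m_0$-fresh in each order. Then
$(c,F(\tilde g))$ lies in $X$, and by stability so does $(c,F(g'))$. Finally, every
element of $G(m_0)$ is the restriction of an integral one along a scalar matrix.
\end{proof}

\subsection{Real, complex, and $p$-adic tensors}
Let $K_0$ be $\RR$, $\CC$, or $\QQ_p$. We call a subset of $K_0^l$
\emph{semialgebraic} if it is definable in the field $K_0$, where for $\CC$ we add a
predicate for $\RR$. A \emph{topological formula} is built from equations $\Phi=0$ and
semialgebraic conditions on scalars, by means of connectives, quantifiers, and one more
operation: closure with respect to some of the free variables, the others being held
fixed. In the complexity, a closure counts as a block.

\begin{cor}\label{cor:Top}
Theorem~\ref{thm:Parm} and the last assertion of Theorem~\ref{thm:Main} hold for
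topological formulas over $K_0$. Here a general $\pi$ is one in a suitable nonempty
Zariski-open subset of $K_0^{n\times m}$.
\end{cor}

\begin{proof}
Let $K=\bigcup_jK_0((\tau^{1/j}))$ with the $\tau$-adic valuation, so that
$\kappa=K_0$. For $K_0=\RR$ this field is real closed, and for $K_0=\QQ_p$ it is
$p$-adically closed. So $K$ is an elementary extension of $K_0$
\cite{Tar51,AK65,PR84}; the complex case follows from the real one. The topology on
$K$ defined by its order, its real subfield, or its $p$-adic valuation is the
$\tau$-adic topology. Over $K$, the closure of $\phi(c,X)$ is therefore defined by
\[ \forall\varepsilon\neq0\ \exists c'\ \exists X'\
\big(\phi(c',X')\wedge\|c-c'\|\leq|\varepsilon|\wedge\|X-X'\|\leq|\varepsilon|\big). \]
So a topological formula becomes, over $K$, an ordinary formula of the same
complexity, and both theorems apply to it.

In each fixed dimension, a topological formula is a first-order formula about
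coordinates, so it has the same truth value over $K_0$ and $K$ at points over $K_0$.
Stability and the equalities \eqref{eq:Impl} and \eqref{eq:Parm} are also first-order
statements for fixed dimensions. Hence all assertions transfer to $K_0$.
\end{proof}

\subsection{The algorithms}

\begin{cor}\label{cor:Decide}
Consider topological formulas over $K_0$ with rational constants.
\begin{enumerate}
\item The set of dimensions in which a sentence holds is finite or cofinite, and there
is an algorithm $\decide$ that computes it.
\item There is an algorithm that, given a formula defining a stable $X$, computes
quantifier-free descriptions of the semialgebraic sets $X(m_0)$ and $A$ in
\eqref{eq:Impl} and \eqref{eq:Parm}.
\end{enumerate}
\end{cor}

\begin{proof}
The algorithm $\decide$ reads off $d,q,s$ and computes $m_0$. For each $n\leq m_0$ it
writes the sentence in coordinates and decides it over $K_0$ \cite{Tar51,AK65}. By
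Corollary~\ref{cor:Top}, applied to the empty tuple, the answer for $m_0$ is the answer
for all larger $n$. For (2), write the definitions of $X(m_0)$ and $A$ in coordinates
and eliminate the quantifiers \cite{Tar51,Mac76,PR84}.
\end{proof}

For ordinary formulas, the proof of (1) works over every $K$ as in
Section~\ref{sec:Prelim} whose theory, with the valuation and the scalar relations in
use, is decidable.

\subsection{Exponents}
Let $K_0$ be $\RR$ or $\CC$. Let $\alpha:P\to Q$ be a morphism over $K_0$ between sums
of at most $s$ Schur functors of degrees between $1$ and $d$, and write $\alpha_n$ for
its instance in dimension $n$. Take $m_0$ for $q=2$. Over $\CC$, the boundedness of
the pole orders in (1) below is due to \cite{BDES23b}, whose method gives no effective
bound.

\begin{cor}\label{cor:Exponents}
For fixed positive integers $a,b$, each of the following statements holds either for
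all $n\geq m_0$ or for none.
\begin{enumerate}
\item Every point in the Euclidean closure of $\im\alpha_n$ equals
$\lim_{\tau\to0}\alpha_n(y(\tau))$ for a Laurent series $y(\tau)$ with a pole of order
at most $a$.
\item On every ball there is a constant $B$ such that
$\operatorname{dist}(y,\alpha_n^{-1}(0))^a\leq B\,|\alpha_n(y)|^b$, for the Euclidean
norms.
\end{enumerate}
\end{cor}

\begin{proof}
Over $K_0((\tau))$, the condition on a point $x$ in (1) reads
\[ \exists Y\ \big(\|Y\|\leq|\tau^{-a}|\wedge\|\alpha(Y)-x\|\leq|\tau|\big). \]
Both this condition and membership in the closure are preserved and reflected by
general restriction between any two dimensions $\geq m_0$. This proves the claim
for (1).

Statement (2) is equivalent to the following sentence over the Puiseux field $K$:
\[ \forall c\,\forall Y\,\Big(\|Y\|\leq1\wedge\|\alpha(Y)\|\leq|c^a|\ \Rightarrow\
\exists Y'\,\big(\alpha(Y')=0\wedge\|Y-Y'\|\leq|c^b|\big)\Big). \]
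Indeed, an inequality as in (2) transfers to $K$, and every integral $Y$ lies in a
ball of real radius. Conversely, if on some ball no constant works, then by transfer
the inequality with $B=\tau^{-1}$ fails at some integral $Y$. The sentence then fails
for this $Y$ and any $c$ with $|c^a|=\|\alpha(Y)\|$. Now apply Theorem~\ref{thm:Main}.
\end{proof}

\section{Two limitations}\label{sec:Limits}

\subsection{Contraction}
Our language cannot evaluate a tensor at a vector. This restriction is necessary.

\begin{prop}
Add variables $v$ for vectors in $K^n$, and atomic formulas
$X(v,\cdot)=X'(v',\cdot)$ for $X,X'$ of order two. Then over any field, the set of
sentences that hold in all dimensions is undecidable.
\end{prop}

\begin{proof}
Nondegeneracy of a bilinear form is now definable. Nondegenerate forms $X_0,X_i$
determine an invertible map $g_i$ by $X_i(v,\cdot)=X_0(g_iv,\cdot)$, and every
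invertible map arises in this way. Given a finitely presented group $H$ and a word $w$,
we can therefore write a sentence which says that every homomorphism
$H\to\mathrm{GL}_n(K)$ kills $w$. Finitely generated linear groups are residually
finite \cite{Mal40}, and finite groups are linear. So the sentence holds for all $n$ if
and only if $w$ is trivial in every finite quotient of $H$. By Slobodskoi's theorem
\cite{Slo81}, no algorithm decides this.
\end{proof}

\subsection{Positivity}
Blatter \cite{Bla24} calls a stable subset $X$ of a real polynomial functor
\emph{semialgebraic} if each $X(n)$ is semialgebraic and \eqref{eq:Impl} holds for some
value of $m_0$. By Corollary~\ref{cor:Top}, stable sets defined by topological formulas
are of this kind, and so are their images and closures. In \cite[\S5.1]{Bla24} it is
conjectured that the image of every semialgebraic subset under a morphism is
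semialgebraic. Pointwise inequalities between forms give a counterexample.

\begin{prop}
Let $Y(n)$ be the set of triples $(c,f,p)$ of a real number, a quartic form, and a
quadratic form such that $p\geq0$ and $p^2\leq f\leq cp^2$ on $\RR^n$. Then $Y$ is
semialgebraic in Blatter's sense, but its projection $X$ to the pairs $(c,f)$ is not.
\end{prop}

\begin{proof}
The set $Y$ is stable and is determined by restrictions to lines. Let $n\geq2$ and
$f(v)=(\sum v_i^2)^2+\sum v_i^4$. On the unit sphere, $f$ takes its maximum $2$ exactly
at the signed unit vectors, and its minimum $1+1/n$ exactly at the points
$(\pm1,\ldots,\pm1)/\sqrt n$. A quadratic form has the same average on these two sets.
So $(c,f)\in X(n)$ forces $c\geq c_n:=2/(1+1/n)$.

Let $\Sigma_j$ be the part of the sphere where $v_j^2\leq1-1/n$. On this compact set,
$f$ takes the value $2$ only where $v_j=0$, and the value $1+1/n$ only where
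$v_j^2=1/n$. Put $p_\varepsilon=\sum v_i^2-\varepsilon v_j^2$. As
$\varepsilon\downarrow0$, we have
$f/p_\varepsilon^2=f\cdot(1+2\varepsilon v_j^2)+O(\varepsilon^2)$ on the sphere, and so
by compactness
\[ \max_{\Sigma_j}f/p_\varepsilon^2=2+o(\varepsilon),\qquad
\min_{\Sigma_j}f/p_\varepsilon^2=(1+1/n)(1+2\varepsilon/n)+o(\varepsilon). \]
For small $\varepsilon>0$ the quotient $c$ of these two numbers is less than $c_n$, and
it does not depend on $j$.

The image of a linear map $\pi:\RR^{n-1}\to\RR^n$ is orthogonal to some unit vector
$u$. If $u_j^2\geq1/n$, then the unit vectors in the image lie in $\Sigma_j$. So a
positive multiple of $\pi^*p_\varepsilon$ shows that $(c,\pi^*f)\in X(n-1)$. As
$(c,f)\notin X(n)$, the set $X$ is not determined in dimension $n-1$, and $n$ was
arbitrary.
\end{proof}

\section{Conclusion}
Implicitisation and parameterisation in polynomial functors are instances of a single
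principle: first-order properties of tensors survive general restriction to an explicit
dimension. The proof uses linear algebra over valued fields and no Noetherianity, which
is why it reaches real and $p$-adic closures. It yields a decision procedure for all
dimensions at once. The principle fails when the language is enlarged by contraction
or by pointwise inequalities.

\end{document}
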